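\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Null Recurrent Markov Shifts]{Similarity and Entropy Classify Null Recurrent Markov Shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two aperiodic null recurrent Markov shifts are isomorphic if and only if they are similar and have the same normalized entropy, finite or infinite. They are similar if and only if the chains can be coupled so that a positive proportion of their returns are simultaneous. We also construct an uncountable family of nonisomorphic Markov shifts with equal entropies and asymptotically equal renewal sequences. Thus entropy and the asymptotic type provided by rational ergodicity are not complete invariants, and in fact no classification by countable structures is possible.
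\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the isomorphism problem for Markov shifts that preserve an infinite measure. Mixing finite state Markov shifts are classified by their entropy \cite{Or70,FO70}, but null recurrent ones are not. Aaronson \cite{Aa77} introduced rational ergodicity and weak rational ergodicity in order to define a second invariant for them, the asymptotic type of the return sequence. Adams and Silva \cite{AS15} showed that these two ergodic properties are different, and Aaronson and Weiss \cite{AW16} gave further examples of $\beta$-rational ergodicity. We return to the problem for which the properties were introduced.

The closest isomorphism theorem we know is due to Aaronson and Keane \cite{AK94}. They use relative isomorphisms of Bernoulli shifts to treat chains whose renewal sequences become equal after multiplication by positive recurrent ones. This applies to centered random walks on $\Z$ with a finite seventh moment, and by work of Aaronson, Liggett and Picco \cite{ALP94} to those with finite variance. Here we give a necessary and sufficient condition for all aperiodic null recurrent chains, with no assumption of moments, regular variation, finite entropy or a common renewal factor. The condition involves an optimal coupling and is not a closed formula. Our examples show that it cannot be replaced by the asymptotics of the renewal sequence.

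By a {\bf chain} we mean an irreducible, aperiodic, null recurrent stochastic matrix $P=(p_{ij})$ on a countable set, with a distinguished state $o$. Its {\bf Markov shift} $T_P$ is the two-sided shift with the stationary Markov measure $m_P$, normalized by $m_P(x_0=o)=1$. It is conservative and ergodic. Set
\[
u_n(P)=p^{(n)}_{oo},\quad a_n(P)=\sum_{k=0}^{n-1}u_k(P),\quad
h(P)=-\sum_{i,j}m_P(x_0=i)\,p_{ij}\log p_{ij}.
\]
Then $h(P)\in(0,\infty]$ is the entropy of an excursion from $o$, and it is the Krengel entropy of $T_P$ \cite{Kr67}.

Let $Q$ be another chain and $0<c<\infty$. A {\bf $c$-joining} is a $T_P\times T_Q$-invariant measure with marginals $m_P$ and $c\,m_Q$. The shifts are {\bf similar} if they have a $c$-joining for some $c$; see \cite{Aa97}. We call $T_Q$ a {\bf $c$-factor} of $T_P$ if some equivariant map carries $m_P$ to $c\,m_Q$. If the map is invertible the shifts are {\bf $c$-isomorphic}, and they are {\bf isomorphic} if this holds for some $c$. Finally, start both chains at their distinguished states, and let $0=\tau_0<\tau_1<\cdots$ and $0=\tau'_0<\tau'_1<\cdots$ be the times of their visits to these states. The {\bf overlap} is
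\[
\omega_N(P,Q)=\sup\ \E\,\big|\{\tau_0,\dots,\tau_{N-1}\}\cap\{\tau'_0,\dots,\tau'_{N-1}\}\big|,
\]
the supremum being over all couplings of the two sequences.

We use the Baire category approach to Ornstein's theorem, due to Burton and Rothstein (see \cite{BKS00}), and a form of the marriage lemma of Keane and Smorodinsky \cite{KS79}. In finite measure one improves a joining by rebuilding it from independent blocks. In infinite measure two such sequences of blocks need not stay aligned, and then they do not give a joining. The new idea is to retain the given joining on a sparse set of marks, and to rebuild only what lies between the marks.

\section{Construction of the Models and Examples}

\subsection{Renewal shifts}
Let $\nu$ be a probability on a countable set of {\bf steps}. Each step has a length in $\N$, and we assume that the lengths that occur have greatest common divisor $1$. Lay a two-sided sequence of independent steps end to end on $\Z$, with one of them starting at $0$. Let $x_t$ be the step starting at $t$, and put $x_t=*$ if there is none. The times $t$ with $x_t\ne *$ are the {\bf points} of $x$.

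The law of $x$ is called the {\bf Palm measure}. It is the restriction to $A=\{x_0\neq *\}$ of a unique $\sigma$-finite measure $m$ that is invariant under the shift $\sigma$ and carried by $\bigcup_t\sigma^tA$. We call this system a {\bf renewal shift}. Its entropy is $H(\nu)$. For example, $T_P$ is the renewal shift whose steps are the excursions from $o$.

We embed the steps in a compact, metrizable, zero-dimensional space $\mathcal L$, and regard $m$ as a Radon measure on the locally compact space
\[
X=(\mathcal L\sqcup\{*\})^{\Z}\setminus\{*^{\Z}\}.
\]
We often use Kac's formula. If $\lambda$ is a conservative invariant measure, almost every orbit meets $F$, and $r_F$ is the return time to $F$, then
\[
\lambda(E)=\int_F\sum_{0\le t<r_F}1_E\circ\sigma^t\,d\lambda .
\]

\subsection{Labels}
Fix $p_j\in(0,1/2)$, $j\ge1$, with $\sum_jH(p_j,1-p_j)=\log2$. Let $\beta=(\beta_j)$ be independent $\{0,1\}$-valued {\bf labels}, where $\beta_j=1$ with probability $p_j$. Since $\sum p_j<\infty$, the sequence $\beta$ takes countably many values.

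\begin{lemma}\label{normal}
Up to a constant factor in the measure, each $T_P$ is isomorphic to a renewal shift with steps $(w,\beta)$, where $w$ is independent of $\beta$ and the length depends only on $w$.
\end{lemma}

\begin{proof}
Choose three different excursions $a,b,e$. Occurrences of the words $eab$ and $eba$ in the sequence of excursions cannot overlap. Cut the path at the start of each occurrence. The pieces are independent and identically distributed. Each consists of one of the two words followed by a word $w$ containing neither. The choice between $eab$ and $eba$ is a fair bit, which is independent of $w$ and does not affect the length. Since $w$ can be empty or any single excursion, the lengths have greatest common divisor $1$.

Bernoulli shifts on countable alphabets with the same finite entropy are isomorphic \cite{Or70,Sm72}. So we may replace the sequence of bits by a sequence of independent copies of $\beta$, leaving the words $w$ unchanged.
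\end{proof}

For these steps we take $\mathcal L$ to be the product of $\{0,1\}^{\N}$ with the one-point compactification of the set of words $w$.

\subsection{$\rho$-family}
Let $L_k=2^{4k^2}$ and $\rho=(\rho_k)\in[1/2,3/4]^{\N}$. The states of the chain $P_\rho$ are the sequences in $\{0,1\}^{\N}$ with finitely many zeros, and $o=(1,1,\dots)$. The coordinates move independently. At each time, coordinate $k$ is redrawn with probability $1/L_k$, and its new value is then $1$ with probability $\rho_k$.

All transition probabilities are positive. The stationary weight of a state is the product of $(1-\rho_k)/\rho_k$ over its zeros, and the total weight is infinite. Also
\begin{equation}\label{renewal}
u_n(P_\rho)=\prod_kv^k_n,\qquad v^k_n=\rho_k+(1-\rho_k)(1-1/L_k)^n .
\end{equation}
For $n\le L_k$ this is at least a constant times $2^{-k}$, so $\sum u_n=\infty$ and $P_\rho$ is null recurrent. The entropies of the rows are bounded below, so $h(P_\rho)=\infty$.

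\section{Main Results}
The three theorems of this section are proved, in order, in the remaining three sections.

\begin{theorem}\label{Iso}
Let $P$ and $Q$ be chains whose shifts have a $c$-joining. Then $T_Q$ is a $c$-factor of $T_P$ if and only if $h(P)\ge c\,h(Q)$. The shifts are $c$-isomorphic if and only if $h(P)=c\,h(Q)$.
\end{theorem}

\begin{theorem}\label{Sim}
The shifts $T_P$ and $T_Q$ are similar if and only if
\[
\limsup_{N\to\infty}\frac{\omega_N(P,Q)}{N}>0 .
\]
In that case $c=\lim_n a_n(Q)/a_n(P)$ is the only constant for which they have a $c$-joining.
\end{theorem}

\begin{theorem}\label{Family}
The shifts of $P_\rho$ and $P_{\rho'}$ are isomorphic if and only if
\[
\sum_k|\rho_k-\rho'_k|<\infty.
\]
Otherwise they are not even similar.
\end{theorem}

\begin{corollary}
The shifts $T_P$ and $T_Q$ are isomorphic if and only if
\[
\limsup_{N\to\infty}\frac{\omega_N(P,Q)}N>0\quad\text{and}\quad h(P)=h(Q)\lim_{n\to\infty}\frac{a_n(Q)}{a_n(P)} .
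\]
For chains of infinite entropy, such as aperiodic recurrent random walks on infinite groups, similarity and isomorphism coincide. Two Markov shifts that are factors of each other are isomorphic.
\end{corollary}

\begin{proof}
A factor map gives a joining, so the first two statements follow from Theorems \ref{Iso} and \ref{Sim}. In the last statement the two constants must be $c$ and $1/c$, and hence $h(P)=c\,h(Q)$.
\end{proof}

\begin{corollary}
There is a continuous family of chains $P^I$, $I\subset\N$, all of infinite entropy, such that $u_n(P^I)/u_n(P^{I'})\to1$ for all $I,I'$, and such that the shifts of $P^I$ and $P^{I'}$ are isomorphic exactly when $\sum_{k\in I\triangle I'}1/k<\infty$. In particular, there is no Borel assignment of countable structures to chains that is a complete isomorphism invariant of their shifts.
\end{corollary}

\begin{proof}
Put $t_k=1_I(k)/(10k)$, $\rho_{2k-1}=\frac35e^{t_k}$ and $\rho_{2k}=\frac35e^{-t_k}$, and let $P^I=P_\rho$. Theorem \ref{Family} gives the isomorphism criterion. By \eqref{renewal},
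\[
u_n(P_\rho)=(1+o(1))\,v_n^k\prod_{j<k}\rho_j\qquad\text{for }\ \sqrt{L_{k-1}L_k}\le n<\sqrt{L_kL_{k+1}} .
\]
Two of our sequences satisfy $\rho_k-\rho'_k\to0$ and $\prod_{j<k}\rho_j/\rho'_j\to1$, so their renewal sequences are asymptotically equal. Finally, by Hjorth's turbulence theorem \cite{Hj00}, the relation $\sum_{k\in I\triangle I'}1/k<\infty$ is not Borel reducible to isomorphism of countable structures.
\end{proof}

\section{Isomorphic Markov Shifts}
We write $\sigma$ for the shift on a product space as well, and identify a subset of either factor with its preimage in the product. Every joining is conservative, since its marginals are. Rational ergodicity enters through the following lemma, which is essentially due to Aaronson \cite{Aa77}.

\begin{lemma}\label{constant}
If $\lambda$ is a $c$-joining of $T_P$ and $T_Q$, then $a_n(Q)/a_n(P)\to c$, and $\lambda$ is an average of ergodic $c$-joinings.
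\end{lemma}

\begin{proof}
Let $A$ and $B$ be the events that the respective chains are at their distinguished states at time $0$. By \cite{Aa77}, each of these sets $F$ satisfies the inequality that defines rational ergodicity:
\[
\int_F\Big(\sum_{k<n}1_F\circ\sigma^k\Big)^2d\lambda=O\bigg(\Big(\int_F\sum_{k<n}1_F\circ\sigma^k\,d\lambda\Big)^2\bigg).
\]
Moreover, in a conservative ergodic system all sets satisfying this inequality have asymptotically equal return sequences $\sum_{k<n}\lambda(F\cap\sigma^{-k}F)/\lambda(F)^2$. For $A$ and $B$ these sequences are $a_n(P)$ and $a_n(Q)/c$. This proves the lemma for ergodic $\lambda$.

In general, write $\lambda$ as an average of ergodic measures $\lambda_\theta$ with $\lambda_\theta(A)=1$. Almost surely $c_\theta=\lambda_\theta(B)\in(0,\infty)$. The two Palm measures are ergodic for the induced maps, so they are extreme among invariant probabilities. Hence almost every $\lambda_\theta$ is a $c_\theta$-joining. By the ergodic case $c_\theta$ does not depend on $\theta$, so it equals $c$.
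\end{proof}

For the rest of this section the shifts are in the form given by Lemma \ref{normal}, on spaces $(X,m)$ and $(Y,m')$. Rescaling a measure changes the entropy and the constant $c$ consistently, so this loses no generality. Let $h,h'$ be the entropies of the steps, and put $A=\{x_0\ne*\}$ and $B=\{y_0\ne*\}$. The main step is the following approximation.

\begin{proposition}\label{approx}
Suppose $h\ge ch'$. Let $\lambda$ be an ergodic $c$-joining, and let $E_1,\dots,E_r$ be products of compact open sets. Let $D\subset B$ be a compact open set depending only on $y_0$, and let $\epsilon>0$. Then there are an ergodic $c$-joining $\lambda'$ and a measurable set $C\subset X$ such that
\[
|\lambda'(E_i)-\lambda(E_i)|<\epsilon\quad(1\le i\le r),\qquad \lambda'(C\triangle D)<\epsilon .
\]
\end{proposition}

Choose $J$ so that $E_1,\dots,E_r$ and $D$ do not depend on the labels with index greater than $J$. For $j>J$ put
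\[
p=p_j,\qquad p'=1-(1-p)^{1/c}.
\]
All limits below are taken as $j\to\infty$. Thus $p\to0$ and $cp'/p\to1$. ``With high probability'' means with probability tending to $1$.

We will {\bf mark} the points of $x$ independently with probability $p$, and those of $y$ independently with probability $p'$. In $x$, the label $\beta_j$ records the marks. The marks cut a configuration into {\bf blocks}, which are finite strings of steps. A block $\xi$ has $N(\xi)$ steps and total length $\ell(\xi)$. Let $\pi$ be the law of a block of $x$, with $\beta_j$ omitted. Its number of steps is geometric with mean $1/p$, and the steps are independent. Let $\pi'$ be the law of a block of $y$. Given the positions of its marks, a configuration consists of independent blocks with these laws conditioned on their lengths.

A block laid down at a given position is regarded as a configuration, equal to $*$ elsewhere. The position is $0$ unless another is specified. Call a measurable set $E\subset X\times Y$ {\bf local} if it does not depend on labels with index greater than $J$ and if, for some $R$, it depends only on the times in $[-R,R]$ and requires a point of $x$ or of $y$ there. For a pair of blocks define
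\[
n_E(\xi,\eta)=|\{t:\sigma^t(\xi,\eta)\in E\}|,\qquad
\Delta_E(\xi,\eta)=p\,|n_E(\xi,\eta)-\lambda(E)N(\xi)| .
\]
Changing the pair at $n$ times changes $\Delta_E$ by $O_E(pn)$. Let $\Delta$ be the maximum of $\Delta_E$ over $E_1,\dots,E_r,B,D$, and let $D(\eta)=\{t:\sigma^t\eta\in D\}$. Note that $n_B=N(\eta)$ and $n_D=|D(\eta)|$.

We use repeatedly that a measure on pairs whose marginals are dominated by two probabilities extends to a coupling of these probabilities. The first lemma on blocks lets us move their endpoints.

\begin{lemma}\label{move}
Fix $d,d'\in\Z$. There are couplings of two blocks $\xi,\tilde\xi$, each with law $\pi$, such that with high probability $\ell(\tilde\xi)=\ell(\xi)+d'-d$, and $\tilde\xi$ laid at $d$ differs from $\xi$ at no more than $4p^{-1/2}$ times. The same holds for $\pi'$.
\end{lemma}

\begin{proof}
Let $n=\lfloor p^{-1/2}\rfloor$, and let $f$ be the law of the length of a step. Consider a string of independent steps whose number is binomial with parameters $n$ and $1/2$. Its length has law $((\delta_0+f)/2)^{*n}$. The support of $(\delta_0+f)/2$ contains $0$ and generates $\Z$. By Ornstein's coupling \cite{Or69}, the total variation distance between this law and any fixed translate of it tends to $0$.

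We can therefore couple two such strings $\xi_-,\tilde\xi_-$, and independently two more $\xi_+,\tilde\xi_+$, so that with high probability
\[
\ell(\tilde\xi_-)=\ell(\xi_-)-d,\qquad \ell(\tilde\xi_+)=\ell(\xi_+)+d'.
\]
Let $\xi_0$ be an independent block with law $\pi$. The strings $\xi_-\xi_0\xi_+$ and $\tilde\xi_-\xi_0\tilde\xi_+$ are related as required. Adding at most $2n$ to the geometric number of steps changes its law by at most $2np\to0$. So a correction on an event of probability $o(1)$ makes both marginals equal to $\pi$. The proof for $\pi'$ is identical.
\end{proof}

A block of $x$ on $[s,s')$ and a block of $y$ on $[s+d,s'+d')$ are {\bf $K$-partners}, with {\bf offsets} $(d,d')$, if $|d|,|d'|\le K$ and $s'-s>4K$. This relation depends only on the positions of the marks, and each block has at most one $K$-partner.

\begin{lemma}\label{marks}
There are numbers $\epsilon_K\to0$ and, for each $j$, an invariant measure extending $\lambda$ to marked pairs, with the following properties.
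\begin{enumerate}
\item Given $(x,y)$, the points of $x$ are marked independently with probability $p$. Likewise, those of $y$ are marked independently with probability $p'$.
\item Fix $K$ and condition on a mark of $x$ at $0$. With probability at least $1-\epsilon_K-o(1)$, the block $\xi$ starting at $0$ has a $K$-partner $\eta$. On this event, with the blocks in their actual positions, $\Delta_E(\xi,\eta)\to0$ in probability for each local $E$.
\end{enumerate}
\end{lemma}

The new marks of $x$ replace its old labels $\beta_j$. This changes neither the law of $x$ nor the measure of a local set.

\begin{proof}
The functions $1_A$ and $c^{-1}1_B$ have the same integral. Hence there are functions $k_d\ge0$, $d\in\Z$, with
\[
\sum_dk_d=1_A,\qquad\sum_dk_d\circ\sigma^{-d}=c^{-1}1_B.
\]
This is Hopf's greedy construction. Go through the integers $d$ in some order, and let $k_d$ be the minimum of what remains of $1_A$ and the composition with $\sigma^d$ of what remains of $c^{-1}1_B$. The final remainders have equal integrals, and no translate of the support of one meets the support of the other. They vanish by ergodicity. Put $\epsilon_K=2\int\sum_{|d|>K}k_d\,d\lambda$ and $k(s,t)=k_{t-s}(\sigma^s(x,y))$.

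Let $e^{-\mu}=1-p$. Given $(x,y)$, send from each $s$ to each $t$ an independent Poisson number of tokens with mean $\mu k(s,t)$. Mark a point of $x$ if it sends a token, and a point of $y$ if it receives one. The numbers sent by different points are independent with mean $\mu$. The numbers received are independent with mean $\mu/c$. This proves (1).

Condition on a mark of $x$ at $0$. Then $(x,y)$ has law $\lambda|_A$. The next mark is at the $N$th point $\ell$ after $0$, where $N$ is geometric and independent of $(x,y)$. With probability $1-O(p)$, the points $0$ and $\ell$ send one token each. Since $\lambda|_A$ is invariant under the induced map, both tokens travel at most $K$ with probability at least $1-\epsilon_K-o(1)$.

Let $I=[-K,\ell+K]$. Given $(x,y,N)$, the expected number of tokens sent to $I$ from outside $[0,\ell]$ is
\begin{equation}\label{stray}
\mu\Big(c^{-1}|\{t\in I:y_t\ne*\}|-\sum_{s\in[0,\ell]}\sum_{t\in I}k(s,t)\Big).
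\end{equation}
Apply the ergodic theorem to the induced map on $A$. The first term in parentheses is $N+o(N)$ in probability. The second is at most $N+1$, and for each fixed $K'$ it is at least $(1-\epsilon_{K'})N-o(N)$, as one sees by counting only $|s-t|\le K'$. Since $\mu N$ is tight, \eqref{stray} tends to $0$ in probability. Also $\ell\ge N>4K$ with high probability. Thus, with the stated probability, the two tokens give the only marks of $y$ in $I$, and these bound a $K$-partner.

Finally, $n_E(\xi,\eta)$ differs from $\sum_{0\le t<\ell}1_E(\sigma^t(x,y))$ by $O_E(K+1)$. By the ergodic theorem and Kac's formula, this sum is $\lambda(E)N+o(N)$ in probability.
\end{proof}

Next we remove the offsets. They may be correlated with the blocks, so moving the endpoints of only one block could change its law.

\begin{lemma}\label{align}
Given finitely many local sets $E$, there are couplings of $\pi$ and $\pi'$ such that $\ell(\xi)=\ell(\eta)$ with high probability, and each $\Delta_E(\xi,\eta)$ tends to $0$ in probability.
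\end{lemma}

\begin{proof}
Fix $K$. In Lemma \ref{marks}, consider the law of $(\xi,\eta)$ on the event that there is a partner. Its first marginal is at most $\pi$. The events that $x$ and $y$ have a mark at $0$ have measures $p$ and $cp'$. By shift invariance and uniqueness of partners, the second marginal is therefore at most $(cp'/p)\pi'$. Multiply this law by $\min(1,p/(cp'))$ and extend it. We obtain a coupling of $\pi$ and $\pi'$, with random offsets $(d,d')\in[-K,K]^2$. With probability at least $1-\epsilon_K-o(1)$ we have $\ell(\eta)=\ell(\xi)+d'-d$, and each $\Delta_E$ is $o(1)$ when $\eta$ is laid at $d$.

Fix a large integer $W$. Given $(\xi,\eta,d,d')$, choose $v$ and $v'$, each uniform on $\{1,\dots,W\}^2$, so that $v=v'+(d,d')$ with probability at least $1-2K/W$. Use Lemma \ref{move} to move the endpoints of $\xi$ by $v$ and those of $\eta$ by $v'$. Each of $v,v'$ separately is independent of the blocks, so the new blocks still have laws $\pi$ and $\pi'$.

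With probability at least $1-\epsilon_K-2K/W-o(1)$, the new blocks occupy the same interval and only $O(p^{-1/2})$ times have been changed. Translate that interval to start at $0$. The lemma follows by letting $K$ and $W/K$ tend to infinity slowly with $j$.
\end{proof}

The next lemma is the only one that uses the entropies.

\begin{lemma}\label{code}
Let $0<\delta<1/2$. For all large $j$ there are a coupling of $\pi$ and $\pi'$, and a map $\xi\mapsto\phi(\xi)\subset[0,\ell(\xi))\cap\Z$ with $|\phi(\xi)|\le cN(\xi)+1/p$, such that with probability at least $1-\delta$,
\begin{equation}\label{success}
\ell(\xi)=\ell(\eta),\qquad\Delta(\xi,\eta)\le\delta,\qquad p\,|\phi(\xi)\triangle D(\eta)|\le\delta .
\end{equation}
\end{lemma}

\begin{proof}
It is enough to obtain \eqref{success}. We can then intersect $\phi(\xi)$ with $[0,\ell(\xi))$, and replace it by the empty set if it is too large. This preserves \eqref{success}, because $|D(\eta)|\le N(\eta)\le cN(\xi)+\delta/p$ on that event. We start from the coupling in Lemma \ref{align}.

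\smallskip\noindent
{\bf Case 1:} $h<\infty$. Let $\bar\eta$ be $\eta$ with only its first $J$ labels retained. Its steps have entropy $\bar h'<h'$. Since $h\ge ch'$, we can fix $J'\ge J$ such that the block $\bar\xi$, obtained by retaining $J'$ labels of $\xi$, has steps of entropy $\bar h>c\bar h'$. Take $j>J'$. The quantities $\ell$, $\Delta$ and $D(\eta)$ depend only on these truncated blocks. By the law of large numbers and $\Delta_B\to0$, we have in probability
\[
-\log\pi(\bar\xi)=\bar hN(\xi)+o(1/p),\qquad
-\log\pi'(\bar\eta)=c\bar h'N(\xi)+o(1/p).
\]
As $pN(\xi)$ converges in law to an exponential variable, $\pi(\bar\xi)/\pi'(\bar\eta)\to0$ in probability. Hence there is a finite set of pairs $(\bar\xi,\bar\eta)$, of probability at least $1-\delta/2$, on which
\[
\ell(\xi)=\ell(\eta),\qquad\Delta\le\delta,\qquad\pi(\bar\xi)\le\tfrac\delta2\,\pi'(\bar\eta).
\]

Restrict the coupling to this set. Among the nonnegative measures on the set with the same marginals as the restriction, choose an extreme point. Its support, viewed as a bipartite graph, has no cycle, since the weights on a cycle could be perturbed with alternating signs. Choose a root in each tree of this forest. A vertex $\bar\xi$ with at least two neighbors has a child $\bar\eta$, and different vertices have different children. The total $\pi$-probability of such vertices is therefore at most $\frac\delta2\sum\pi'(\bar\eta)\le\delta/2$.

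If $\bar\xi$ has exactly one neighbor $\bar\eta$, set $\phi(\xi)=D(\bar\eta)$. Otherwise let $\phi(\xi)$ be empty. Extend the extreme measure to a coupling of the truncated blocks, and then fill in the remaining labels independently. This gives \eqref{success}.

\smallskip\noindent
{\bf Case 2:} $h=\infty$. Let $G\subset X$ be the event that $x$ has a point in $[-R,R]$. Choose $R$ so that $\lambda(D\setminus G)<\delta^2/10$, and include $D\setminus G$ among the local sets in Lemma \ref{align}. Let $n=\lfloor\delta'/p\rfloor$, where $\delta'>0$ will be chosen small.

With probability at least $1-\delta'$ we have $N(\xi)>n$. In that case write $\xi=\xi^1\xi^2$, where $\xi^2$ consists of the last $n$ steps. Let $Z$ record $\xi^1$ and the multiset of steps in $\xi^2$. Given $Z$, the string $\xi^2$ is uniform over the $M$ distinct arrangements of this multiset. For any finite partition of the steps, Stirling's formula and the law of large numbers show that $n^{-1}\log M$ is at least the entropy of the partition minus $o(1)$, in probability. Since $h=\infty$, it follows that $n^{-1}\log M\to\infty$ in probability.

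Let $\zeta$ be the set of $t\in D(\eta)$ within distance $R$ of a point of $\xi^1$. Given $Z$, it takes at most $V=2^{(2R+1)N(\xi)}$ values. Since $N(\xi)/n$ is tight, $V/M\to0$ in probability. Round the conditional probabilities of these values down to multiples of $1/M$. This gives a function of the arrangement whose law, given $Z$, is within $V/M$ of that of $\zeta$. We take this function as $\phi(\xi)$, and let $\phi(\xi)$ be empty if $N(\xi)\le n$.

Now keep $(Z,\eta)$ and resample the arrangement. We can do so in such a way that it is still uniform given $Z$, and $\phi(\xi)=\zeta$ except with conditional probability $V/M$. The new block has law $\pi$, has the same length, and differs from the old one at no more than $2n$ times. Thus $\Delta\le O(\delta')+o(1)$. Moreover,
\[
p\,|D(\eta)\setminus\zeta|\le\lambda(D\setminus G)\,pN(\xi)+(2R+1)\delta'+o(1).
\]
As $pN(\xi)$ has mean $1$, the first term is at most $\delta/2$ with probability at least $1-\delta/5$. Choosing $\delta'$ small enough gives \eqref{success}.
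\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
We will choose $K$ large, then $\delta$ small, and then $j$ large. Fix $(d,d')\in[-K,K]^2$. Take the coupling from Lemma \ref{code}, and move the endpoints of $\eta$ by $(d,d')$ using Lemma \ref{move}. Call a pair {\bf good} for these offsets if $\ell(\eta)=\ell(\xi)+d'-d$ and, with $\eta$ laid at $d$,
\[
\Delta(\xi,\eta)\le2\delta,\qquad p\,|\phi(\xi)\triangle D(\eta)|\le2\delta .
\]
For large $j$ the resulting pair is good with probability at least $1-2\delta$.

We need couplings conditioned on the lengths. Let $q,q'$ be the laws of the lengths under $\pi,\pi'$. Let $g(\ell)$ be the probability that the pair is good and $\ell(\xi)=\ell$. Restrict the coupling to this event, and divide it by $\max\{q(\ell),q'(\ell+d'-d)\}$. The result extends to a coupling of $\pi$ conditioned on length $\ell$ and $\pi'$ conditioned on length $\ell+d'-d$. Let $b_{d,d'}(\ell)$ be the probability that this coupling gives a pair that is not good. Then
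\begin{equation}\label{conditional}
\sum_\ell q(\ell)\,b_{d,d'}(\ell)\le\sum_\ell\big(\max\{q(\ell),q'(\ell+d'-d)\}-g(\ell)\big)\le4\delta .
\end{equation}

Now take the invariant measure of Lemma \ref{marks}, and retain only the two sets of marks. Given these sets, fill in each pair of $K$-partners using the conditioned coupling for its lengths and offsets. Fill in each remaining block using $\pi$ or $\pi'$ conditioned on its length. Make all these choices independently. Record the marks of $x$ in the labels $\beta_j$, and forget the marks of $y$.

Call the resulting invariant measure $\tilde\lambda$. In each coordinate the marks have the correct distribution, and given the marks the blocks are independent with the correct conditional laws. So $\tilde\lambda$ is a $c$-joining.

Let $\E$ denote expectation given a mark of $x$ at $0$, and let $\xi$ be the block starting there. Its length $\ell$ has law $q$. By Lemma \ref{marks}, and by \eqref{conditional} summed over all offsets, the probability that $\xi$ is not part of a good pair is at most
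\[
\gamma=\epsilon_K+4(2K+1)^2\delta+o(1).
\]
Put $\Sigma_i=\sum_{0\le t<\ell}1_{E_i}(\sigma^t(x,y))$. Since $E_i$ requires a point of $x$ near time $0$, we always have $\Sigma_i=O(N(\xi))$. On a good pair, $\Sigma_i=n_{E_i}(\xi,\eta)+O(K+1)$. Also $\E(pN(\xi))^2\le2$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{close}
p\,\E\,|\Sigma_i-\lambda(E_i)N(\xi)|=O(\delta+\sqrt\gamma)+o(1).
\end{equation}
Here and below the implied constants do not depend on $K$, $\delta$ or $j$.

Let $C$ be the set of $x$ such that $0\in s+\phi(\xi)$, where $\xi$ is the block of $x$ covering time $0$ and $s$ is its starting time. This is a measurable subset of $X$, because the marks of $x$ are labels. Use Kac's formula, the bound $|\phi(\xi)|\le cN(\xi)+1/p$, and the definition of a good pair. They give
\[
\tilde\lambda(C\setminus D)=O(\delta+\sqrt\gamma),\qquad
\tilde\lambda(C)=p\,\E|\phi(\xi)|\ge\lambda(D)-O(\delta+\sqrt\gamma).
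\]
Since $\tilde\lambda(D)=\lambda(D)$, it follows that $\tilde\lambda(C\triangle D)=O(\delta+\sqrt\gamma)$.

Finally, by Lemma \ref{constant}, $\tilde\lambda$ is an average of ergodic $c$-joinings $\lambda_\theta$. Apply Kac's formula, for the marks of $x$, to each of them. This shows that the average of $|\lambda_\theta(E_i)-\lambda(E_i)|$ is at most the left side of \eqref{close}. Thus the average of
\[
\lambda_\theta(C\triangle D)+\sum_i|\lambda_\theta(E_i)-\lambda(E_i)|
\]
is $O(\delta+\sqrt\gamma)+o(1)$. This is less than $\epsilon$ for suitable $K$, $\delta$ and $j$, so one of the $\lambda_\theta$ serves as $\lambda'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Iso}]
Krengel entropy is the measure of a set times the entropy of the induced map, and is independent of the set \cite{Kr67}. Inducing on $B$ and on its preimage shows that a $c$-factor satisfies $h\ge ch'$, with equality for a $c$-isomorphism.

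Conversely, suppose $h\ge ch'$. Consider the invariant Radon measures on $X\times Y$ with marginals at most $m$ and $c\,m'$. They form a compact metrizable space in the vague topology, which is generated by the measures of products of compact open sets. By ergodicity the marginals are multiples of $m$ and $m'$. So the $c$-joinings are the measures at which the lower semicontinuous functions $\lambda(A)$ and $\lambda(B)$ attain their upper bounds $1$ and $c$. They form a $G_\delta$ set. Let $\mathcal J$ be the closure, within this set, of the ergodic $c$-joinings. It is a Polish space, and it is nonempty by Lemma \ref{constant}.

For $D$ as in Proposition \ref{approx} and $n\ge1$, let $\mathcal U(D,n)$ be the set of $\lambda\in\mathcal J$ such that $\lambda(C\triangle D)<1/n$ for some compact open $C\subset X$. It is open, because
\[
\lambda(C\triangle D)=m(C)+c\,m'(D)-2\lambda(C\times D).
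\]
It is dense by Proposition \ref{approx}, since sets of finite $m$-measure can be approximated by compact open sets.

There are countably many pairs $(D,n)$. So for a residual set of $\lambda\in\mathcal J$, each $1_D$ agrees almost everywhere with a function of $x$. The sets $D$ and their shifts separate the points of $Y$. Hence $y=\Phi(x)$ almost everywhere, for an equivariant map $\Phi$ that carries $m$ to $c\,m'$.

If $h=ch'$, we can also exchange the two shifts. Then $x$ is a function of $y$ for a residual set of $\lambda$ in the same space $\mathcal J$. A joining in both residual sets is the graph of a $c$-isomorphism.
\end{proof}

\section{Similar Markov Shifts}
In this section we regard $T_P$ and $T_Q$ as the renewal shifts of their excursions. Thus $A$ and $B$ are again the visits to the distinguished states.

\begin{proof}[Proof of Theorem \ref{Sim}]
The statement about $c$ is in Lemma \ref{constant}. Suppose the shifts are similar, and take an ergodic $c$-joining $\lambda$. After shifting the second coordinate, we may assume $\lambda(A\cap B)>0$. The restriction of $\min(1,1/c)\lambda$ to $A\cap B$ has marginals dominated by the two Palm measures, so it extends to a coupling of them.

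By Hopf's ratio ergodic theorem, for almost every pair in $A\cap B$ the common points have density $\lambda(A\cap B)$ among the points of $x$. They have density $\lambda(A\cap B)/c$ among the points of $y$. So the number of common points among the first $N$ of each is $(\min(1,1/c)\lambda(A\cap B)+o(1))N$. Fatou's lemma gives $\liminf\omega_N/N>0$.

Conversely, suppose $\omega_N>\epsilon N$ for infinitely many $N$. For each such $N$, choose a coupling of the return times with expected overlap greater than $\epsilon N$, and extend it to a coupling $(x,y)$ of the Palm measures. Define
\[
\lambda_N=\frac1N\,\E\sum_{0\le t<\min(\tau_N,\tau'_N)}\delta_{\sigma^t(x,y)} .
\]
The Palm measures are invariant under the induced maps. So Kac's formula shows that the marginals of $\lambda_N$ are at most $m_P$ and $m_Q$. Also $\lambda_N(A\cap B)>\epsilon$, and $\|\lambda_N-\sigma_*\lambda_N\|\le2/N$.

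Let $\lambda$ be a vague limit point. It is invariant, and it is nonzero because $A\cap B$ is compact and open. Its marginals are invariant and dominated by $m_P$ and $m_Q$, so by ergodicity they are positive multiples of these measures. A multiple of $\lambda$ is therefore a $c$-joining for some $c$.
\end{proof}

\section{Non-Isomorphic Examples}
The chains $P_\rho$ have infinite entropy, so by Theorem \ref{Iso} it remains to decide when they are similar. Primes refer to $\rho'$. Let $U_k$ be the event that, at time $0$, all coordinates of $P_\rho$ with index at least $k$ equal $1$. Then $U_1=A$, the sets $U_k$ increase to the whole space, and their measures are
\[
M_k=\prod_{j<k}\rho_j^{-1}\le2^k .
\]
The following lemma says that $U'_k$ varies too slowly to distinguish $A$ from the rest of $U_k$.

\begin{lemma}\label{slow}
If $\lambda$ is a $c$-joining of the shifts of $P_\rho$ and $P_{\rho'}$, then
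\[
\lambda(A\cap U'_k)=\frac{\lambda(U_k\cap U'_k)}{M_k}+O(2^{-k}).
\]
\end{lemma}

\begin{proof}
Let $k\ge2$ and $F=1_A-1_{U_k}/M_k$. Independence of the coordinates gives, for $t\ge0$,
\[
0\le\int F\cdot F\circ\sigma^t\,d\lambda=\prod_{j\ge k}v^j_t\,\Big(\prod_{j<k}v^j_t-\prod_{j<k}\rho_j\Big)\le\sum_{j<k}(1-1/L_j)^t .
\]
Put $n=\sqrt{L_{k-1}L_k}$, so that $L_{k-1}/n=n/L_k=2^{2-4k}$. The average $\bar F=\frac1n\sum_{0\le t<n}F\circ\sigma^t$ satisfies $\|\bar F\|_2^2\le4L_{k-1}/n$. Hence
\[
\Big|\int_{U'_k}\bar F\,d\lambda\Big|\le\Big(\frac{4cM'_kL_{k-1}}{n}\Big)^{1/2}=O(2^{-k}).
\]
For $0\le t<n$, the chain can leave $U'_k$ by time $t$ only if a coordinate with index at least $k$ is redrawn. Thus
\[
\lambda(U'_k\triangle\sigma^{-t}U'_k)\le4cM'_k\,n/L_k=O(2^{-k}).
\]
Since $\lambda$ is invariant and $|F|\le1$, the integrals of $F$ and $\bar F$ over $U'_k$ differ by $O(2^{-k})$. This proves the lemma.
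\end{proof}

\begin{proof}[Proof of Theorem \ref{Family}]
Suppose $\lambda$ is a $c$-joining. The numbers $\alpha_k=\lambda(A\cap U'_k)$ increase to $1$, and the numbers $\alpha'_k=\lambda(B\cap U_k)$ increase to $c$. Apply Lemma \ref{slow} in both directions. For large $k$ we obtain
\[
\log M_k-\log M'_k=\log\alpha'_k-\log\alpha_k+O(2^{-k}).
\]
The right side has bounded variation in $k$. The increments of the left side are $\log\rho'_k-\log\rho_k$, so $\sum|\rho_k-\rho'_k|<\infty$.

Conversely, suppose this sum is finite, and let $r_k=\min(\rho_k,\rho'_k)$. Run the two chains together, redrawing their $k$th coordinates at the same times. Draw the new pair from the coupling $\kappa_k$ of the two laws that gives mass $r_k$ to $(1,1)$. The states of the coupled chain are the sequences $(z_k)$ of pairs that are eventually $(1,1)$, and $\prod_k(\kappa_k(z_k)/r_k)$ is a stationary weight.

The resulting measure on paths has marginals
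\[
\Big(\prod_k\rho_k/r_k\Big)m_{P_\rho}\qquad\text{and}\qquad\Big(\prod_k\rho'_k/r_k\Big)m_{P_{\rho'}} .
\]
Both products are finite, so the shifts are similar. By Theorem \ref{Iso} they are isomorphic.
\end{proof}

\end{document}
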